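\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\MS}{\operatorname{MS}}
\newcommand{\WF}{\operatorname{WF}_h}
\newcommand{\Op}{\operatorname{Op}_h}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Zeros of stadium eigenfunctions]{Zeros and mass of eigenfunctions of the Bunimovich stadium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the zeros of the Husimi functions of Dirichlet eigenfunctions of any Bunimovich stadium equidistribute in phase space, with no exceptional subsequence. This confirms a prediction of Leboeuf, Tualle and Voros for the stadium, where quantum unique ergodicity is known to fail. We also show that the complex zeros of the eigenfunctions themselves obey Zelditch's limit law along the full sequence.

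Both results come from a lower bound for the mass: an eigenfunction of frequency $\lambda$ has mass at least $e^{-o(\lambda)}$ on every open set. The main step is to show that the jump in the curvature of the boundary diffracts every wave that is not exponentially small near it.
\end{abstract}

\maketitle

\section{Introduction}
Let $D$ be a Bunimovich stadium, that is, the set of points at distance less than $1$ from a segment $[-a,a]\times\{0\}$ with $a>0$. Its boundary consists of two flat sides and two semicircular \emph{caps}, which meet at four \emph{junctions}. We parametrize it counterclockwise by arc length, $s\mapsto q(s)$ with $s\in\R/L\mathbb Z$, and write $\nu$ for the outer normal. The billiard map $T$ acts on the annulus $\cA=(\R/L\mathbb Z)\times(-1,1)$, whose second coordinate $\sigma$ is the tangential component of the velocity. It preserves $ds\,d\sigma$, and Bunimovich \cite{Bu} proved that it is ergodic.

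Let $u$ be a Dirichlet eigenfunction, and put
\[
-\Delta u=\lambda^2u,\qquad \|u\|_{L^2(D)}=1,\qquad h=\lambda^{-1},\qquad w=h\,\partial_\nu u .
\]
The usual picture of $u$ in phase space is the Husimi function $e^{-\sigma^2/h}|\cB w(s-i\sigma)|^2$, where
\begin{equation}\label{eq:bargmann}
\cB w(z)=\int_\R e^{-(z-t)^2/2h}\,w(t)\,dt .
\end{equation}
The function $\cB w$ is entire and $L$-periodic, and its zeros form the \emph{stellar representation} of $u$. Their position depends strongly on the table. In a disc, for example, $w$ may be taken to be a multiple of $\cos ns$, and then all the zeros lie on the line $\sigma=0$. On the basis of numerical experiments, Leboeuf and Voros \cite{LV} proposed that the zeros of a chaotic system spread over the whole phase space. Tualle and Voros \cite{TV} carried this picture over to plane billiards. See \cite[Section 5.5]{No} for a survey.

The known route to such a statement passes through the mass. Nonnenmacher and Voros \cite{NV} and Shiffman and Zelditch \cite{SZ} proved that equidistribution of mass implies equidistribution of zeros. Rudnick \cite{Ru} did the same for modular forms, and Zelditch \cite{Ze} for the complex zeros of eigenfunctions on closed analytic manifolds. In the stadium, quantum ergodicity \cite{GL,HZ} supplies the required input along a subsequence of density one. This route cannot reach the remaining eigenfunctions, because Hassell \cite{Ha} showed that for almost every stadium there is a subsequence whose mass does not equidistribute (see also \cite{LL}). Two questions are left open:
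\begin{itemize}
\item[1)] Do the zeros of the exceptional eigenfunctions equidistribute nonetheless?
\item[2)] Can an exceptional eigenfunction be exponentially small on an open set, as happens in a disc or an ellipse?
\end{itemize}
We answer both for every $a>0$.

\subsection{Zeros in phase space and in the complex domain}
We identify $z=s-i\sigma$ with $(s,\sigma)$ and count zeros with multiplicity.

\begin{theorem}\label{thm:husimi}
Let $\phi$ be continuous and compactly supported in $\cA$. As $\lambda\to\infty$ along any sequence of Dirichlet eigenfunctions of $D$,
\[
\frac{2\pi}{\lambda}\sum_{\cB w(z)=0}\phi(z)\longrightarrow\iint_{\cA}\phi(s,\sigma)\,ds\,d\sigma .
\]
\end{theorem}

The eigenfunction itself extends holomorphically to
\[
D_\C=\{X+iY\in\C^2:\ X\in D,\ |Y|<\dist(X,\partial D)\}.
\]
Its zeros there follow the law that Zelditch \cite{Ze} found for quantum ergodic sequences.

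\begin{theorem}\label{thm:complex}
Along any sequence of Dirichlet eigenfunctions of $D$ with $\lambda\to\infty$,
\[
\lambda^{-1}\log|u(X+iY)|\longrightarrow|Y|\qquad\text{in }L^1_{\mathrm{loc}}(D_\C).
\]
Hence $\lambda^{-1}$ times the current of integration over $\{u=0\}\subset D_\C$ converges to $\frac i\pi\partial\bar\partial|Y|$.
\end{theorem}

\subsection{Mass on open sets}
For a general open set $\Omega\subset D$, unique continuation gives $\|u\|_{L^2(\Omega)}\gg e^{-C\lambda}$, and correspondingly $u$ vanishes to order $O(\lambda)$, as in the work of Donnelly and Fefferman \cite{DF}. Both bounds are attained in a disc. On closed surfaces of negative curvature, Dyatlov, Jin and Nonnenmacher \cite{DJN} proved a lower bound independent of $\lambda$. No such bound is expected for all $\Omega$ in the stadium, on account of the bouncing ball modes. Burq and Zworski \cite{BZ} proved one when $\Omega$ is a neighbourhood of the two closed half-discs, and Burq, Hassell and Wunsch \cite{BHW} proved a polynomial lower bound for the half-discs themselves. For an arbitrary open set we know of no published improvement on $e^{-C\lambda}$.

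\begin{theorem}\label{thm:mass}
Let $\Omega\subset D$ be open and non-empty, and let $\varepsilon>0$. Every normalized Dirichlet eigenfunction satisfies
\[
\|u\|_{L^2(\Omega)}\gg_{\Omega,\varepsilon}e^{-\varepsilon\lambda}.
\]
Moreover, the order of vanishing of $u$ is $o(\lambda)$, uniformly on compact subsets of $D$.
\end{theorem}

The proofs are by contradiction and give no rate of convergence. The Dirichlet condition is used in an essential way in Section 3.

In Section 2 we reduce the three theorems to one statement about the analytic microsupport of $w$, and reduce that statement to three propositions. Section 3 proves the main one, on diffraction at a junction. Section 4 concerns the billiard orbits that issue from a junction, and Section 5 the eigenfunctions that avoid all four junctions.

\section{Zeros and the microsupport}
From now on we fix a sequence of eigenfunctions with $h\to0$. A quantity is \emph{exponentially small} if it is $O(e^{-c/h})$ for some $c>0$. A sequence $v$ of periodic functions is \emph{tempered} if $\|v\|_{L^1}\ll h^{-N}$ for some $N$. Its \emph{microsupport} $\MS(v)$ is the closed set defined as follows: $(s_0,\sigma_0)\notin\MS(v)$ if $e^{-\sigma^2/2h}\cB v(s-i\sigma)$ is exponentially small, uniformly near $(s_0,\sigma_0)$. It depends only on the restriction of $v$ to a neighbourhood of $s_0$, and it contains the semiclassical wavefront set $\WF(v)$; see \cite{Mar}. All our results rest on the following theorem.

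\begin{theorem}\label{thm:MS}
For every sequence of Dirichlet eigenfunctions of $D$ we have $\cA\subset\MS(w)$.
\end{theorem}

We first record some standard identities. For $v\in H^2(D)\cap H^1_0(D)$ and $X_0\in\R^2$, Rellich's identity with the multiplier $(X-X_0)\cdot\nabla$ gives
\begin{equation}\label{eq:rellich}
\int_{\partial D}(X-X_0)\cdot\nu\,|h\partial_\nu v|^2ds=2\|v\|^2+O\big(\|(h^2\Delta+1)v\|\,\|\nabla v\|\big).
\end{equation}
In particular $\|w\|_{L^2}\ll1$. Let $\Phi(X)=\frac i4H_0^{(1)}(|X|/h)$ be the outgoing fundamental solution. By Green's formula,
\begin{equation}\label{eq:green}
\int_{\partial D}\Phi(X-q(s))\,w(s)\,ds=
\begin{cases}hu(X)&X\in D,\\ 0&X\notin\overline D.\end{cases}
\end{equation}
For $Z=X+iY$ with $|Y|<|X|$ put $\langle Z\rangle=(Z_1^2+Z_2^2)^{1/2}$. Hankel's expansion shows that there $\Phi(Z)=h^{1/2}A(Z;h)e^{i\langle Z\rangle/h}$, where $A$ is an elliptic classical analytic symbol. If $\langle Z\rangle=\alpha+i\beta$, then $\alpha^2-\beta^2=|X|^2-|Y|^2$ and $\alpha\beta=X\cdot Y$. It follows that
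\begin{equation}\label{eq:im}
-\Im\langle X+iY\rangle\le|Y|,\quad\text{with equality if and only if }X\cdot Y=-|X||Y|.
\end{equation}
Thus \eqref{eq:green} extends $u$ to $D_\C$, and locally uniformly
\begin{equation}\label{eq:upper}
|u(X+iY)|\ll h^{-1}e^{|Y|/h},\qquad |\cB w(s-i\sigma)|\ll e^{\sigma^2/2h}.
\end{equation}

We quote two lemmas. The first is the compactness theorem for subharmonic functions combined with Hartogs' lemma.

\begin{lemma}[{\cite[Theorem 4.1.9]{Ho}}]\label{lem:hartogs}
Let $\psi_j$ be subharmonic on a connected open set, and let $\Psi$ be continuous there. Suppose that $\psi_j\le\Psi+o(1)$ locally uniformly. Then either $\psi_j\to\Psi$ in $L^1_{\mathrm{loc}}$, or there are a ball, a constant $c>0$ and a subsequence such that $\psi_j\le\Psi-c$ on the ball.
\end{lemma}

The second says that any FBI transform may be used in place of $\cB$.

\begin{lemma}[{Sj\"ostrand \cite[Sections 6 and 7]{Sj}, \cite[Section 2.6]{HS}}]\label{lem:FBI}
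Let $\varphi(z,s)$ be holomorphic near $(z_0,s_0)\in\C\times\R$, and suppose that at this point
\[
\varphi_s=-\sigma_0\in\R,\qquad\Im\varphi_{ss}>0,\qquad\varphi_{zs}\ne0 .
\]
Let $A$ be an elliptic classical analytic symbol, let $I$ be a small interval around $s_0$, and put $\Psi(z)=\max_{s\in I}(-\Im\varphi(z,s))$. For tempered $v$, we have $(s_0,\sigma_0)\notin\MS(v)$ if and only if
\[
e^{-\Psi(z)/h}\int_Ie^{i\varphi(z,s)/h}A(z,s;h)\,v(s)\,ds
\]
is exponentially small, uniformly near $z_0$.
\end{lemma}

The references state this for a fixed distribution. The proof expresses one transform in terms of the other up to an exponentially small kernel, so it applies to tempered sequences.

We also use the two constants theorem repeatedly, in the following form. Suppose that $f$ is holomorphic with $|f|\le M$ on a domain in $\C$ or $\C^2$, and that $|f|\le m$ on a real ball in that domain. Then $|f|\le m^\vartheta M^{1-\vartheta}$ on any given compact subset, where $\vartheta>0$ depends only on the shapes of the three sets.

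The passage from Theorem \ref{thm:MS} to the zeros follows \cite{NV,SZ}. The observation that a subexponential lower bound for the mass suffices for this purpose is made explicit, for modular forms, by Lester, Matom\"aki and Radziwi\l\l\ \cite{LMR}.

\begin{proof}[Proof of Theorems \ref{thm:husimi} and \ref{thm:complex}]
Apply Lemma \ref{lem:hartogs} on $\cA$ to $h\log|\cB w|$, with $\Psi=\sigma^2/2$. Theorem \ref{thm:MS}, applied to subsequences, excludes the second alternative. Taking Laplacians in the first gives Theorem \ref{thm:husimi}.

Now apply the lemma on $D_\C$ to $h\log|u|$, with $\Psi=|Y|$, and suppose that the second alternative holds. Choose $Z_0=X_0+iY_0$ in the ball so that $Y_0\neq0$ and the ray $X_0+\R_+Y_0$ meets $\partial D$ at a point $q(s_0)$ that is not a junction. Put $e=-Y_0/|Y_0|$, and let $n$ be a unit vector orthogonal to $e$. Then $Z_0-q(s_0)=\xi e$ with $\Re\xi>0>\Im\xi$.

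We use \eqref{eq:green} at the points $Z_0+zn$ with $z\in\C$ small. By \eqref{eq:im}, the part of the integral outside a small interval around $s_0$ is exponentially smaller than $e^{|Y|/h}$. On this interval the phase is $\varphi(z,s)=\langle Z_0+zn-q(s)\rangle$, and at $(0,s_0)$
\[
\varphi_s=-e\cdot q',\qquad\varphi_{ss}=\frac{(n\cdot q')^2}{\xi}-e\cdot q'',\qquad\varphi_{zs}=-\frac{n\cdot q'}{\xi}.
\]
Here $n\cdot q'\ne0$, and the weight of Lemma \ref{lem:FBI} is $|\Im(Z_0+zn)|$ by \eqref{eq:im}. That lemma gives $(s_0,e\cdot q'(s_0))\notin\MS(w)$, contrary to Theorem \ref{thm:MS}. This proves the convergence in Theorem \ref{thm:complex}. The statement on currents follows from the Poincar\'e--Lelong formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
By Theorem \ref{thm:complex}, no sequence of eigenfunctions is exponentially small on a fixed complex ball. By \eqref{eq:upper}, $|u|\ll h^{-1}e^{2r/h}$ on a small complex ball of radius $2r$ centred in $D$.

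If $\|u\|_{L^2(\Omega)}$ were exponentially small along a sequence, interior estimates would give $|u|\ll e^{-c/h}$ on a real disc. The two constants theorem would then give $|u|\ll h^{-1}e^{(2r-\vartheta c)/h}$ on the concentric complex ball of radius $r$, with $\vartheta$ absolute. If $u$ vanished to order at least $c/h$ at points converging in $D$, the Schwarz lemma would give $|u|\ll h^{-1}2^{-c/h}e^{2r/h}$ on the complex balls of radius $r$ about these points. For small $r$ both conclusions are impossible.
\end{proof}

\subsection{Proof of Theorem \ref{thm:MS}}
Put $e(\theta)=(\cos\theta,\sin\theta)$ and
\[
Ev(\theta)=\int_{\partial D}e^{-iq(s)\cdot e(\theta)/h}\,v(s)\,ds .
\]
Green's formula for $u$ and a plane wave gives
\begin{equation}\label{eq:Ew}
Ew=0 .
\end{equation}
We identify $(\theta,p)$ with the line $\{X:X\cdot e'(\theta)=-p\}$, oriented by $e(\theta)$. In this way $\MS(Ev)$ becomes a set of oriented lines.

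\begin{lemma}\label{lem:lines}
Let $v$ be tempered, and let the line $\ell=(\theta_0,p_0)$ meet $D$. Suppose that $v$ is exponentially small in $L^1$ near one point of $\ell\cap\partial D$, and let $q(s_0)$ be the other point. If $q(s_0)$ is not a junction, then $\ell\in\MS(Ev)$ if and only if $(s_0,e(\theta_0)\cdot q'(s_0))\in\MS(v)$.
\end{lemma}

\begin{proof}
We have $\cB Ev(z)=\int K(z,q(s))v(s)\,ds$, where
\[
K(z,X)=\int_\R e^{-(z-t)^2/2h-iX\cdot e(t)/h}\,dt .
\]
Let $z=\theta-ip$, and move the contour to $\R+i\beta$ with $\beta$ small. At $t+i\beta$, the real part of $h$ times the exponent is at most
\[
\tfrac12p^2-\tfrac14(t-\theta)^2+\beta\,(p+X\cdot e'(\theta))+O(\beta^2).
\]
Hence $e^{-p^2/2h}|K(z,X)|\ll e^{-cd^2/h}$, where $d$ is the distance from $X$ to the line $(\theta,p)$. So only a small interval around $s_0$ matters.

Put $f(t,s)=-q(s)\cdot e(t)$. On this interval, analytic stationary phase \cite[Section 2]{Sj} gives $K=h^{1/2}Ae^{i\varphi/h}$ up to an exponentially smaller error. Here $A$ is an elliptic classical analytic symbol and $\varphi$ is the critical value of $\frac i2(z-t)^2+f(t,s)$. At $(\theta_0-ip_0,s_0)$,
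\[
\varphi_s=f_s,\qquad\varphi_{ss}=f_{ss}-\frac{f_{ts}^2}{i+f_{tt}},\qquad\varphi_{zs}=\frac{if_{ts}}{i+f_{tt}} .
\]
Since $\ell$ is transversal to $\partial D$, we have $f_{ts}\ne0$. Lemma \ref{lem:FBI} applies, with $\Psi=p^2/2$.
\end{proof}

Call $(s,\sigma)\in\cA$ \emph{regular} if $q(s)$ is not a junction. Suppose that $\zeta$ and $T\zeta$ are regular. Split $w$ into two parts, each vanishing near one end of the chord from $\zeta$ to $T\zeta$. Then \eqref{eq:Ew} and Lemma \ref{lem:lines} show that
\begin{equation}\label{eq:invariance}
\zeta\in\MS(w)\iff T\zeta\in\MS(w).
\end{equation}

We say that the sequence \emph{avoids} a junction if $\|u\|_{H^1(D\cap N)}$ and $\|w\|_{L^2(\partial D\cap N)}$ are exponentially small for some fixed disc $N$ centred at that junction. The next three propositions are proved in Sections 3, 4 and 5.

\begin{proposition}\label{prop:junction}
Let $q(s_0)$ be a junction. Suppose that for some $\sigma_0\in(-1,1)$ the two points $T^{\pm1}(s_0,\sigma_0)$ are regular and lie outside $\MS(w)$. Then the sequence avoids $q(s_0)$.
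\end{proposition}

\begin{proposition}\label{prop:fan}
Let $q(s_0)$ be a junction, and let $V\subset\cA$ be a non-empty open set lying over a cap. For an open and dense set of $\sigma\in(-1,1)$, the forward orbit of $(s_0,\sigma)$ enters $V$ before it meets a junction again.
\end{proposition}

\begin{proposition}\label{prop:avoid}
No sequence of eigenfunctions avoids all four junctions.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:MS}]
Suppose that the open set $\cA\setminus\MS(w)$ is not empty. Almost every orbit is regular and visits a cap. By \eqref{eq:invariance}, $\cA\setminus\MS(w)$ therefore contains a non-empty open set $V$ lying over a cap. The involution $(s,\sigma)\mapsto(s,-\sigma)$ conjugates $T$ to $T^{-1}$, so Proposition \ref{prop:fan} also holds for backward orbits.

Given a junction $q(s_0)$, we can thus choose $\sigma_0$ so that both the forward and the backward orbit of $(s_0,\sigma_0)$ enter $V$ before meeting a junction. By \eqref{eq:invariance}, $T^{\pm1}(s_0,\sigma_0)\notin\MS(w)$. Proposition \ref{prop:junction} now shows that the sequence avoids every junction, which contradicts Proposition \ref{prop:avoid}.
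\end{proof}

\section{Diffraction at a junction}
In this section we prove Proposition \ref{prop:junction}. We first show that the absence of a diffracted wave in one direction forces $u$ to be close to a solution $U$ that is analytic across the junction. This solution vanishes on the line containing the flat side, and nearly vanishes on the circle containing the cap. We then use the tangency of these two curves to show that $U$ is small.

By symmetry we may assume that the junction is $(a,-1)$, and we move it to the origin. Then $D\subset\{y>0\}$. Near the origin the boundary is $y=0$ for $x\le0$, and it is
\[
y=\gamma(x):=1-\sqrt{1-x^2}\qquad\text{for }x\ge0 .
\]
Write $\sigma_0=\cos\theta_0$ with $0<\theta_0<\pi$. The outgoing and incoming chords lie on the lines $(\theta_0,0)$ and $(-\theta_0,0)$. Fix $\rho>0$ small in terms of $a$ and $\theta_0$, and put
\[
\Gamma_0=[-\rho,0]\times\{0\},\qquad\Gamma=\{(x,\gamma(x)):0\le x\le\rho\},\qquad(x,y)^*=(x,-y).
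\]

\subsection{Continuation across the junction}
Let $w_0$ be the restriction of $w$ to $\Gamma_0\cup\Gamma$. We have $Ew_0=-E(w-w_0)$, so Lemma \ref{lem:lines} and our hypothesis give $(\pm\theta_0,0)\notin\MS(Ew_0)$. Put $G(\theta)=Ew_0(\theta)-Ew_0(-\theta)$. Then
\begin{equation}\label{eq:Ghole}
(\theta_0,0)\notin\MS(G).
\end{equation}
The flat piece $\Gamma_0$ cancels in $G$, so that
\[
G(\theta)=\int e^{-iX\cdot e(\theta)/h}\,dg(X),
\]
where $g$ is the measure $w\,ds$ on $\Gamma$ minus its mirror image on $\Gamma^*$. This measure has bounded mass and is supported in the cone $|y|\le\rho x$. Since
\[
\big|e^{-iX\cdot e(t+i\beta)/h}\big|=e^{(-x\sin t+y\cos t)\sinh\beta/h},
\]
the entire function $G$ is bounded, uniformly in $h$, on the half-strip
\[
S=\{t+i\beta:\ 0<t<\pi,\ \sin t>\rho,\ \beta>0\}.
\]
The next lemma is a simple instance of the microlocal Holmgren theorem of H\"ormander and Kashiwara (see \cite[Section 8]{Sj}).

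\begin{lemma}\label{lem:holmgren}
The function $G$ is exponentially small on every compact subset of $S$.
\end{lemma}

\begin{proof}
Put
\[
J(t,p)=e^{-p^2/2h}\cB G(t-ip)=\int_\R G(\theta)\,e^{-ip(\theta-t)/h-(\theta-t)^2/2h}\,d\theta .
\]
Then $J\ll1$. By \eqref{eq:Ghole} there are $c,\delta>0$ such that $J\ll e^{-c/h}$ for $|t-\theta_0|\le\delta$ and $|p|\le\delta$. We take $\delta$ so small that $[\theta_0-2\delta,\theta_0+2\delta]$ lies in the base of $S$.

Let $|t-\theta_0|\le\delta$ and let $\beta>0$ be small. On the line $\Im\theta=2\beta$ we have $G\ll1$ for $|\Re\theta-t|\le\delta$, and $G\ll e^{2\beta/h}$ everywhere. If $\beta\le\delta^2/8$, this gives $G\ll e^{(\Re\theta-t)^2/4h}$ on the whole line. Moving the contour to this line, we get $J\ll e^{(2p\beta+2\beta^2)/h}$. By Fourier inversion,
\[
G(t+i\beta)\,e^{\beta^2/2h}=\frac1{2\pi h}\int_\R e^{-p\beta/h}J(t,p)\,dp .
\]
We use the three bounds for $J$ on $p>\delta$, $|p|\le\delta$ and $p<-\delta$ respectively, and obtain
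\[
G(t+i\beta)\ll_\beta h^{-1}\big(e^{-\delta\beta/h}+e^{(\delta\beta-c)/h}+e^{(2\beta^2-\delta\beta)/h}\big).
\]
For a small fixed $\beta$, this shows that $G$ is exponentially small on a segment in $S$. The two constants theorem completes the proof.
\end{proof}

\begin{lemma}\label{lem:U}
There is a holomorphic solution $U$ of $(h^2\Delta+1)U=0$ on the ball $|Z|<\rho/4$ in $\C^2$ that is odd in $y$ and satisfies $|U(Z)|\ll e^{3|Z|/h}$. Moreover, for every $R\ge1$ there is $r(R)>0$ such that for $0<r\le r(R)$,
\begin{equation}\label{eq:close}
|hu(X)-U(X)|\ll_{R,r}e^{-Rr/h}\qquad\text{if }X\in D,\ |X|<\rho/4,\ x\le-r .
\end{equation}
\end{lemma}

\begin{proof}
Let $X\in D$, so that $X^*\notin\overline D$. By \eqref{eq:green},
\[
hu(X)=\int_{\partial D}\big(\Phi(X-q)-\Phi(X^*-q)\big)w\,ds=(\Phi*g)(X)+U_1(X).
\]
Indeed, the flat side on $y=0$ contributes nothing and $\Gamma$ contributes $\Phi*g$. The term $U_1$ comes from the rest of the boundary, which is at distance at least $\rho$ from the origin. It is a solution that is odd in $y$, and \eqref{eq:im} gives $U_1\ll e^{|Z|/h}$ on the ball.

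For real $\eta$ put $k(\eta)=(-\sqrt{1-\eta^2},\eta)$, where $\sqrt{1-\eta^2}=i\sqrt{\eta^2-1}$ if $|\eta|>1$. Since $g$ is supported in $x\ge0$, the plane wave expansion of the Hankel function gives, for $x<0$,
\[
(\Phi*g)(X)=\frac i{4\pi}\int_\R e^{ik(\eta)\cdot X/h}\,\widehat g(\eta)\,\frac{d\eta}{\sqrt{1-\eta^2}},\qquad
\widehat g(\eta)=\int e^{-ik(\eta)\cdot X'/h}\,dg(X').
\]
The function $\widehat g$ is odd and bounded. Let $U_2$ be the part of the integral with $|\eta|\le2$. It is an entire solution, odd in $y$, and $U_2\ll e^{3|Z|/h}$. We take $U=U_1+U_2$.

It remains to bound the part with $|\eta|>2$ when $x\le-r$. There $|e^{ik\cdot X/h}|\le e^{-r(|\eta|-1)/h}$, so the range $|\eta|\ge R+1$ contributes $O(e^{-Rr/h})$. Since $\widehat g(\cosh\beta)=G(\frac\pi2+i\beta)$, Lemma \ref{lem:holmgren} bounds the range $2\le|\eta|\le R+1$ by $O(e^{-c_R/h})$ for some $c_R>0$. So \eqref{eq:close} holds for $r\le c_R/R$.
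\end{proof}

\subsection{Proof of Proposition \ref{prop:junction}}
Let $R$ be large, and let $r\le r(R)$ be small compared with $\rho$. We call a quantity \emph{negligible} if it is
\[
O_{R,r}\big(e^{-(\vartheta R-C)r/h}\big)
\]
with $\vartheta,C>0$ independent of $R$ and $r$. This property is preserved by taking a fixed positive power, and by multiplying by $h^{-N}e^{Cr/h}$. It is therefore propagated by the two constants theorem and by Cauchy's estimates, for functions bounded by $e^{Cr/h}$ on domains of size $r$ and of fixed shape. Put
\[
\mathcal H=\{X\in\overline D:\ 2r\le|X|\le3r\}.
\]

\begin{lemma}\label{lem:trace}
The function $hu-U$ and its gradient are negligible on $\mathcal H$. The function $U(x,\gamma(x))$ and its derivative are negligible on the complex disc $|x|\le4r$.
\end{lemma}

\begin{proof}
The function $u(X)e^{t/h}$ is harmonic in $D\times\R$ and vanishes on the boundary. Within distance $r$ of a point of $\mathcal H\times\{0\}$, this boundary is empty or a piece of a plane or of a circular cylinder. After dilation by $1/r$ these pieces are uniformly analytic. We apply analytic regularity up to the boundary \cite{MN}. It gives an absolute $\varepsilon_0>0$ such that $u$ extends holomorphically to the complex ball of radius $\varepsilon_0r$ about each point of $\mathcal H$, with $u\ll_re^{r/h}$ there.

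By \eqref{eq:close}, $hu-U$ is negligible on the real disc of radius $r/2$ about $(-2r,r)\in\mathcal H$. Applying the two constants theorem along a chain of boundedly many of the complex balls gives the first claim. Since $u=0$ on $\Gamma$, it follows that $U$ is negligible on $\Gamma\cap\mathcal H$. The function $U(x,\gamma(x))$ is holomorphic and $O(e^{Cr/h})$ for $|x|\le5r$, so the second claim follows as well.
\end{proof}

For imaginary $x$ the Helmholtz equation becomes a wave equation, a device that goes back to Lewy \cite{Le}. The line and the circle then bound a cavity that opens from width zero.

\begin{lemma}\label{lem:cusp}
The function $U$ and its gradient are negligible on the ball $|Z|\le4r$.
\end{lemma}

\begin{proof}
For real $t$ and $y$ put $W(t,y)=U(it,y)$, and let $b(t)=-\gamma(it)=\sqrt{1+t^2}-1$. Then
\[
W_{tt}=W_{yy}+h^{-2}W,\qquad W(t,0)=0,
\]
and $0\le b'<1$ for $t\ge0$. Since $U$ is odd in $y$, Lemma \ref{lem:trace} shows that $f(t)=W(t,b(t))$ and $f'(t)$ are negligible for $0\le t\le2r$. Consider the energy
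\[
\mathcal E(t)=\int_0^{b(t)}\big(|W_t|^2+|W_y|^2+h^{-2}|W|^2\big)\,dy .
\]
Its derivative is
\[
\mathcal E'=\frac4{h^2}\Re\int_0^bW\,\overline{W_t}\,dy+\Big[b'\big(|W_t|^2+|W_y|^2+h^{-2}|W|^2\big)+2\Re W_y\overline{W_t}\Big]_{y=b}.
\]
The first term is at most $2\mathcal E/h$. At $y=b$ we have $W=f$, $W_t=f'-b'W_y$ and $W_y\ll_re^{Cr/h}$. Up to a negligible error, the bracket therefore equals
\[
-b'(1-b'^2)|W_y|^2\le0 .
\]
Since $\mathcal E(0)=0$, Gronwall's inequality shows that $\mathcal E\le\epsilon$ on $[0,2r]$, where $\epsilon>0$ is negligible.

Let $r\le t\le2r$. For $0<l\le b(r)$ we have $|W_y(t,0)|\le(\epsilon/l)^{1/2}+l\sup|W_{yy}|$. As $R$ is large, we may take $l=\epsilon^{1/3}$ for small $h$. Thus $U_y(x,0)$ is negligible on the segment $[ir,2ir]$. By the two constants theorem, $m=\sup_{|x|\le r}|U_y(x,0)|$ is negligible too.

Finally, the equation and the oddness of $U$ give
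\[
U(x,y)=\sum_{n\ge0}\frac{(-1)^ny^{2n+1}}{(2n+1)!}\,(\partial_x^2+h^{-2})^nU_y(x,0).
\]
Expand the power, and use Cauchy's estimates together with $\binom nj\le\binom{2n}{2j}$. For complex $|x|\le r/2$ and $|y|\le r/4$ this yields
\[
|U(x,y)|\le m|y|\sum_{j,k\ge0}\Big(\frac{2|y|}r\Big)^{2j}\frac{(|y|/h)^{2k}}{(2k)!}\ll m\,e^{r/h}.
\]
One more application of the two constants theorem proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:junction}]
By Lemmas \ref{lem:trace} and \ref{lem:cusp}, $u$ and $\nabla u$ are negligible on $\mathcal H$. Fix $R$ so large that they are exponentially small there, and then fix $r$. Let $\chi$ be a smooth cutoff equal to $1$ on $|X|\le2r$ and supported in $|X|<3r$. Then $(h^2\Delta+1)(\chi u)$ is exponentially small.

Apply \eqref{eq:rellich} to $\chi u$ with $X_0=(0,-1)$. Near the origin $(X-X_0)\cdot\nu\le-\frac12$, so both $\|\chi u\|$ and $\|\chi w\|$ are exponentially small. Integration by parts gives the same for $\|\nabla(\chi u)\|$.
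\end{proof}

\section{Orbits issuing from a junction}
Let $\mathcal C\subset\cA$ be the part lying over the two open caps, and let $F$ be the first return map of $T$ to $\mathcal C$. A \emph{flight} is the part of a trajectory between two consecutive reflections in the caps. It is either a chord of one cap or a \emph{crossing} from one cap to the other. Unfolding the reflections in the flat sides turns a flight into a segment joining two unit circles.

We call a tangent vector \emph{unstable} if $\dot s\dot\sigma\le0$ and \emph{stable} if $\dot s\dot\sigma\ge0$, and we measure its length by $|\dot s|+|\dot\sigma|$. The following lemma is Bunimovich's defocusing mechanism \cite{Bu,CM} in these coordinates.

\begin{lemma}\label{lem:cones}
There is $\kappa>0$ such that the following holds for every flight. The differential $dF$ maps unstable vectors to unstable vectors, and $dF^{-1}$ maps stable vectors to stable vectors. In both cases the length does not decrease. For a crossing the length grows by a factor of at least $1+\kappa$, and the image lies in the interior of the cone. Moreover, the image of a non-zero unstable vector has $\dot s\ne0$, and the preimage of a stable vector has $|\dot\sigma|\le|\dot s|$.
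\end{lemma}

\begin{proof}
Let the flight go from $(s,\sigma)$ to $(s',\sigma')$ and have length $\tau(s,s')$. Put $\mu=\sqrt{1-\sigma^2}$ and $\mu'=\sqrt{1-\sigma'^2}$. Then $\tau_s=-\sigma$ and $\tau_{s'}=\sigma'$, while
\[
\tau_{ss}=\mu^2/\tau-\mu,\qquad\tau_{s's'}=\mu'^2/\tau-\mu',\qquad\tau_{ss'}=\pm\mu\mu'/\tau .
\]
Hence, in the coordinates $(s,-\sigma)$,
\[
dF=\pm\begin{pmatrix}(\tau-\mu)/\mu'&\tau/(\mu\mu')\\ \tau-\mu-\mu'&(\tau-\mu')/\mu\end{pmatrix},\qquad\det dF=1 .
\]
Let the unfolded flight have direction $e$ and join circles with centres $O$ and $O'$. Then $\tau-\mu-\mu'=(O'-O)\cdot e$, which vanishes for a chord of one cap. For a crossing with $j$ reflections in the flat sides it equals $2a|e_1|+2j|e_2|$. This is at least some $\kappa(a)>0$, because $|e_1|\ge a/\sqrt{1+a^2}$ when $j=0$.

So the matrix has non-negative entries, its diagonal entries are at least $1$, and its first row is positive. For a crossing the off-diagonal entries are at least $\kappa$. In each row the first entry is at most the second. All the claims follow.
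\end{proof}

The computation also applies to flights that begin or end at a junction, if the caps are continued to full circles. The argument below is a version of the proof of Sinai's fundamental theorem (see \cite{CM}).

\begin{proof}[Proof of Proposition \ref{prop:fan}]
The set in question is open, since $T$ is a homeomorphism of $\cA$. We show that it meets a given open interval $I\Subset(-1,1)$. We may assume that the cap lies on the side $s>s_0$.

First, only countably many $\sigma$ lead to a junction again. To see this, suppose that the orbit of $(s_0,\sigma)$ first does so at its $n$th reflection. The vector $(0,1)$ is unstable. By Lemma \ref{lem:cones}, the point where the $n$th chord meets the circle through that junction moves with non-zero speed as $\sigma$ varies. So such $\sigma$ are isolated for each $n$.

Choose a compact set $I'\subset I$ of measure at least $|I|/2$ that avoids this countable set. Let $m_0$ be large in terms of $|I|$, and put
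\[
Q=(s_0,s_0+\delta)\times I'.
\]
By compactness we may take $\delta$ so small that the following holds. Every point within $2\delta$ of $\{s_0\}\times I'$ with $s\ge s_0$ has $\sigma\in I$, and its trajectory completes $m_0$ crossings without meeting a junction after the start.

Call $\zeta\in Q$ \emph{$m$-bad} if its orbit is regular, and one of its flights that is preceded by exactly $m$ crossings passes within $\epsilon_m=2\delta(1+\kappa)^{-m}$ of a junction. Send each $m$-bad point to the first chord of these flights that passes so close. This map is given piecewise by powers of $T$.

It is also injective. Two points with the same image lie on one orbit with no crossing between them. They thus belong to one series of reflections in a cap, whose terms are spaced by $2\arccos|\sigma|$. For small $\delta$ such a series meets $Q$ at most once.

The measure $ds\,d\sigma$ on chords is the measure $d\theta\,dp$ on lines, so the $m$-bad points have measure $O(\epsilon_m)$. Summing over $m\ge m_0$ gives $O(\delta(1+\kappa)^{-m_0})$. By the choice of $m_0$, this is less than the measure of $Q$. By ergodicity there is therefore a point $\zeta\in Q$ that is not $m$-bad for any $m\ge m_0$, and whose forward orbit is regular and dense. For small $\delta$ we can choose $n\ge1$ so that the closed $2\delta$-neighbourhood of $F^n\zeta$ lies in $V$.

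Let $\mathcal C_n\subset\mathcal C$ be the open set of points whose first $n$ flights avoid the junctions. Consider the level curve of $\sigma\circ F^n$ through $\zeta$ in $\mathcal C_n$. By Lemma \ref{lem:cones} it is a graph over $s$ with slope at most $1$. Follow it from $\zeta$ in the direction of decreasing $s$ for as long as possible. We obtain an arc $\omega$ of length at most $2\delta$, with an endpoint $\zeta^*\in\cA\setminus\mathcal C_n$.

For $k\le n$ the curve $F^k\omega$ is stable. Its length is therefore at most $\epsilon_m$, where $m$ is the number of crossings among the first $k$ flights. After unfolding, corresponding flights of $\zeta$ and $\zeta^*$ are segments whose endpoints are within $\epsilon_m$ of each other. If $m\ge m_0$, the flight of $\zeta^*$ contains no junction, because $\zeta$ is not $m$-bad. If $m<m_0$, it contains none apart from the starting point, by the choice of $\delta$.

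Since $\zeta^*\notin\mathcal C_n$, its starting point must be a junction. Thus $\zeta^*=(s_0,\sigma^*)$ with $\sigma^*\in I$. After $n$ flights its orbit is within $2\delta$ of $F^n\zeta$, and hence in $V$.
\end{proof}

\section{Eigenfunctions that avoid the junctions}
Away from the junctions the billiard map is smooth, and we can apply Vacossin's spectral gap for open quantum maps. His theorem rests on the fractal uncertainty principle and on the methods of \cite{DJN}. We use the usual $C^\infty$ semiclassical calculus \cite{Zw}, in which Fourier integral operators are defined up to smoothing operators of size $O(h^\infty)$.

\begin{lemma}[{Vacossin \cite[Theorem 1]{Va}}]\label{lem:gap}
Let $\mathcal Y$ be a finite disjoint union of intervals. Consider a smooth symplectomorphism between relatively compact open subsets of $T^*\mathcal Y$. Suppose that its trapped set $\mathcal T$ is compact, hyperbolic and totally disconnected. Suppose also that $-\log J^u$ has negative pressure on $\mathcal T$, where $J^u$ is the unstable Jacobian. Then there is $c>0$ with the following property.

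Let $\mathcal U$ be a Fourier integral operator associated with this map, microlocally unitary near $\mathcal T$ and of norm at most $1+O(h)$. Let $\alpha$ be a compactly supported symbol. Then for small $h$ the spectral radius of $\mathcal U\Op(\alpha)$ is at most $e^{-c}\sup|\alpha|$.
\end{lemma}

Suppose from now on that our sequence avoids all four junctions, with discs of radius $r$. Put $K=\MS(w)\cap\cA$. Let $K_0\subset K$ consist of the bouncing ball points, which lie over the flat sides and have $\sigma=0$. Put $\Lambda=K\setminus K_0$.

\begin{lemma}\label{lem:horseshoe}
If $\Lambda$ is not empty, it lies in a locally maximal hyperbolic set $\mathcal T$ for $T$ that consists of regular points and contains no bouncing ball point. The set $\mathcal T$ is totally disconnected, and $-\log J^u$ has negative pressure on it.
\end{lemma}

\begin{proof}
No point of $K$ lies over the four discs. By \eqref{eq:Ew} and Lemma \ref{lem:lines}, no point of $T^{\pm1}K$ does either. So $K$ is invariant, by \eqref{eq:invariance}.

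An orbit with $|\sigma|$ close to $1$ has a reflection close to a junction. So does an orbit through a point of a flat side with $|\sigma|$ small and non-zero. Hence $\Lambda$ is compact, and its orbits make a crossing within a bounded number of reflections. By Lemma \ref{lem:cones} and the cone criterion, $\Lambda$ is hyperbolic.

Suppose that $\Lambda$ contains a non-trivial continuum. Following Ma\~n\'e \cite{Man}, take subcontinua whose diameters tend to zero. By expansiveness we can iterate each of them, forward or backward, until its diameter is about to exceed a small constant. A Hausdorff limit of these iterates is a non-trivial continuum in a local unstable or stable manifold. So $\Lambda$ contains an arc, say an unstable one.

The images of this arc avoid the junctions. Those lying over the caps are therefore monotone curves in a rectangle, and their lengths tend to infinity by Lemma \ref{lem:cones}. This is impossible, so $\Lambda$ is totally disconnected.

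By a theorem of Anosov \cite{An}, every neighbourhood of a totally disconnected hyperbolic set contains a locally maximal hyperbolic set that contains it. This gives $\mathcal T$, which is totally disconnected by the same argument. If the pressure were not negative, some basic set in $\mathcal T$ would attract a set of positive measure \cite[Theorem 4.11]{Bo}. That would contradict the ergodicity of $T$.
\end{proof}

\begin{lemma}\label{lem:WF}
We have $\WF(w)\cap\cA\subset K_0$.
\end{lemma}

\begin{proof}
We may assume that $\Lambda$ is not empty. Let $\mathcal Y$ be the union of the four open boundary arcs. Let $\mathcal O$ be a small isolating neighbourhood of $\mathcal T$ whose closure misses $K_0$. Put $w_1=\Op(\psi)w$, where $\psi\in C_c^\infty(\mathcal O)$ equals $1$ near $\mathcal T$. Then $\WF(w_1)\subset\Lambda$, and we must show that $w_1=O(h^\infty)$.

On functions microlocalized in $\mathcal O$ we have $E=E_++E_-+O(h^\infty)$, where $E_\pm$ is obtained by cutting off the kernel to $\mp e(\theta)\cdot\nu>0$. These are elliptic Fourier integral operators. The canonical map of $E_+$ sends a point to the line of its outgoing chord, and that of $E_-$ sends it to the line of its incoming chord. Since $|\partial_s\partial_\theta(q\cdot e)|=\sqrt{1-\sigma^2}$, both operators $(2\pi h)^{-1}E_\pm^*E_\pm$ have principal symbol $(1-\sigma^2)^{-1/2}$.

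The wavefront set of $Ew_1$ consists of lines of chords of orbits in $\Lambda$. On the other hand, $Ew_1=-E(w-w_1)$, and $w-w_1$ has no wavefront set at either end of such a chord. Hence $Ew_1=O(h^\infty)$. Let $P$ have principal symbol $(1-\sigma^2)^{-1/4}$ on $\mathcal O$, and put $v=Pw_1$. Using microlocal inverses, we obtain
\[
v=\mathcal Mv+O(h^\infty),\qquad\mathcal M=-PE_-^{-1}E_+P^{-1}.
\]
The operator $\mathcal M$ quantizes $T$, and $\mathcal M^*\mathcal M=1+O(h)$ microlocally near $\mathcal T$. By polar decomposition, $\mathcal M=\mathcal U\Op(\alpha)$ microlocally near $\mathcal T$, where $\mathcal U$ is as in Lemma \ref{lem:gap} and $\sup|\alpha|\le1+O(h)$.

Suppose that $\|v\|\ge h^N$ along a subsequence. Then we can add to $\mathcal U$ a smoothing operator of rank one and of size $O(h^\infty)$ so that $\mathcal U\Op(\alpha)v=v$ exactly. This contradicts Lemma \ref{lem:gap}. So $v=O(h^\infty)$, and hence $w_1=O(h^\infty)$.
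\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:avoid}]
We return to coordinates centred in the stadium. Let $X\in D$ with $|x|>a$. The kernel in \eqref{eq:green} has the phase $|X-q(s)|$. So the integral is $O(h^\infty)$ unless $\WF(w)$ contains the initial point of a chord through $X$. No bouncing ball chord passes through $X$. By Lemma \ref{lem:WF}, $u$ and $\nabla u$ are therefore $O(h^\infty)$ on compact subsets of $D\cap\{|x|>a\}$.

Let $\chi(x)$ be smooth, equal to $0$ for $x\le a+r/4$ and to $1$ for $x\ge a+r/2$. The part of $\overline D$ on which $\chi$ varies is covered by such a compact set and two of the discs. Hence $(h^2\Delta+1)(\chi u)=O(h^\infty)$.

Take $X_0$ far out on the positive $x$-axis, so that $(X-X_0)\cdot\nu\le-1$ on $\partial D\cap\operatorname{supp}\chi$. Then \eqref{eq:rellich} gives $\|\chi w\|=O(h^\infty)$. The rest of the right cap lies in the discs, and the left cap is treated in the same way. So $w=O(h^\infty)$ in $L^2$ on both caps.

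As in \cite{BHW}, Rellich's identity with the multiplier $x\partial_x$ reads
\[
2\|h\partial_xu\|^2=\int_{\partial D}x\,\nu_x\,|w|^2\,ds .
\]
Since $\nu_x=0$ on the flat sides, $\|\partial_xu\|=O(h^\infty)$. Poincar\'e's inequality now gives $\|u\|=O(h^\infty)$, whereas $\|u\|=1$.
\end{proof}

\end{document}
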